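\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Boundedness of smooth Hermitian minimal models of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that compact complex manifolds with nef and big canonical bundle, of fixed dimension and bounded volume, are the fibers of a single smooth family of finite type. In particular they have finitely many deformation and diffeomorphism types. No K\"ahler assumption is made. This extends the boundedness theorem of Martinelli--Schreieder--Tasin from projective manifolds to all the manifolds in Gill's convergence theorem for the Chern-Ricci flow. The proof rests on a uniform finite determinacy theorem for crepant maps into canonical singularities.
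\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected complex manifold of dimension $n$. A Hermitian metric $\omega$ on $M$ has Chern-Ricci form $\Ric(\omega)=-\ddbar\log\omega^n$, and it can be deformed by the normalized Chern-Ricci flow
\begin{equation}\label{flow}
\frac{\partial}{\partial t}\omega=-\Ric(\omega)-\omega .
\end{equation}
One reason to study \eqref{flow} is to classify complex manifolds that need not be K\"ahler \cite{TW}. This has two parts. One must find the limit of the flow, and one must say how many manifolds lie behind a given limit.

We call $M$ a \emph{smooth Hermitian minimal model of general type} if $K_M$ is nef and big. For these manifolds Gill \cite{G}, extending \cite{Ts, TZ}, proved that every solution of \eqref{flow} tends to a closed positive current which is a K\"ahler-Einstein metric off the null locus of $K_M$. By his uniqueness theorem, this current is pulled back from the singular K\"ahler-Einstein metric \cite{EGZ} of the canonical model
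\begin{equation*}
Y=\mathrm{Proj}\bigoplus_{j\geq 0}H^0(M,jK_M).
\end{equation*}
The metric behavior of the flow has since been studied by Sun \cite{Su1, Su2}. The limit thus sees only the projective variety $Y$, of which $M$ is a crepant resolution. For $n\geq3$, $M$ need not be K\"ahler, or even an algebraic variety.

For projective $M$ the second part is well understood. Each $Y$ has finitely many projective minimal models, by Kawamata--Matsuki \cite{KaM} for $n=3$ and Birkar--Cascini--Hacon--McKernan \cite{BCHM} in general. Using the boundedness of canonical models \cite{HMX}, Martinelli--Schreieder--Tasin \cite{MST} showed that projective minimal models of general type with bounded volume form a bounded family. Their proof follows flops of extremal rays through a family, and it needs an ample line bundle. Outside the projective case, Kaplan--Schedler \cite{KS1, KS2} describe resolutions that are projective locally over the base, and Hubbard \cite{Hu} finds all crepant resolutions of hyperpolygon spaces. Our main result removes projectivity from the boundedness theorem for manifolds:

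\begin{theorem}\label{main}
Fix $n$ and $v$. There is a smooth proper morphism $\cM\to T$ of smooth algebraic spaces of finite type over $\C$ whose fibers are, up to biholomorphism, exactly the smooth Hermitian minimal models of general type of dimension $n$ with $K_M^n\leq v$. In particular, these manifolds have finitely many deformation types and finitely many diffeomorphism types.

Moreover, the number of them with a given canonical model is bounded in terms of $n$ and $v$.
\end{theorem}

So the limit of \eqref{flow}, viewed on $Y$, determines $M$ up to a bounded number of choices. Its volume alone determines the deformation type of $M$ up to finitely many choices. We also obtain a finiteness theorem in Hermitian geometry with no hypothesis on the torsion, the diameter or the full curvature tensor.

\begin{corollary}\label{cor}
Fix $n$ and $v$. Compact connected complex $n$-manifolds that admit a Hermitian metric with
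\begin{equation*}
-\omega\leq\Ric(\omega)\leq0,\qquad \Ric(\omega)<0\ \text{at some point},\qquad \int_M\omega^n\leq v
\end{equation*}
have finitely many deformation and diffeomorphism types.
\end{corollary}

Bigness is essential here. Flopping Clemens' rational curves of large degree on a quintic threefold gives infinitely many topological types of Moishezon manifolds with trivial canonical bundle, all in one bimeromorphic class \cite{Cl, Fr}. Our bounds are not effective, and we do not treat singular minimal models.

We now describe the proof. Since $M$ has no polarization, we bound its coordinate neighborhoods instead of $M$ itself. Let $\Omega$ be a local generator of $\cO(rK_Y)$. In coordinates $x$ near a point of $M$, the map $M\to Y$ is a germ $g$ with
\begin{equation*}
g^*\Omega=(\text{unit})\cdot(dx_1\wedge\dots\wedge dx_n)^{\otimes r}.
\end{equation*}
We call such formal germs \emph{crepant}. Cramer's rule shows that a family of crepant germs into a fixed $Y$ is trivial. The difficulty is that two germs which agree to high order are not known to lie in a family. We overcome this by viewing a germ as a family of discs and using Drinfeld's finite dimensional model for spaces of discs \cite{Dr, GK}. Limits of secants in that model can be computed along curves, and there Cramer's rule applies. This gives an estimate strong enough to run a Newton iteration.

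It follows that a single variety $W\to Y$ contains all crepant germs. Each $M$ is then glued from an open subset of $W$, and we show that only finitely many open subsets occur. The local result behind this does not require the germs to come from a proper resolution:

\begin{theorem}\label{determinacy}
Let $\cY\to S$ be a separated morphism of schemes of finite type over $\C$ whose closed fibers are $n$-dimensional varieties with canonical singularities. There is an integer $m$ with the following property. If $s\in S(\C)$ and
\begin{equation*}
g,g':\Spec\C[[x_1,\dots,x_n]]\to Y_s
\end{equation*}
agree modulo $(x_1,\dots,x_n)^m$, and $g$ is crepant, then $g'=g\circ\phi$ for a formal change of coordinates $\phi$.
\end{theorem}

\section{Preliminaries}

Throughout, $k$ is an algebraically closed field containing $\C$, and varieties are irreducible. We write $A=k[[x_1,\dots,x_n]]$, with maximal ideal $\m$ and order valuation $\ord$. The order of a vector is the least order of its entries.

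Let $Y$ be a normal $n$-dimensional variety over $k$ with $rK_Y$ Cartier. A \emph{germ} is a $k$-morphism $g:\Spec A\to Y$. We write $f(g)\in A$ for the pullback of a function $f$. The germ is \emph{crepant} if it sends the generic point into the smooth locus of $Y$ and pulls back a local generator $\Omega$ of $\cO(rK_Y)$ to a unit times $(dx_1\wedge\dots\wedge dx_n)^{\otimes r}$. A crepant germ is dominant, since its differential has rank $n$. Two germs are \emph{equivalent} if they differ by a $k$-automorphism of $A$.

A morphism to $Y$ from a smooth $n$-dimensional algebraic space is \emph{crepant} if its germs at all closed points are. A \emph{crepant resolution} is a proper birational crepant morphism $M\to Y$ from a smooth irreducible algebraic space. If one exists then $Y$ has canonical singularities, which means that $\Omega$ is regular on every resolution of $Y$.

Suppose that $Y$ is affine and $\Omega$ generates $\cO(rK_Y)$. Let $R$ be a domain containing $k$, and let $\gamma:\Spec R\to Y$ send the generic point into the smooth locus. A $k$-derivation $D$ of $R$ gives a tangent vector $D\circ\gamma^*$ of $Y$ with values in the fraction field of $R$. Given $n$ derivations, we write $\Omega(D_1,\dots,D_n)$ for the value of $\Omega$ on the $r$-th tensor power of the wedge product of these vectors.

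\begin{lemma}\label{cramer}
Assume that $Y$ has canonical singularities and that $R$ is Noetherian and normal. Then
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Omega(D_1,\dots,D_n)\in R$;
\item if $\Omega(D_1,\dots,D_n)$ is a unit, then for every $k$-derivation $D$ of $R$ there are $\zeta_i\in R$ with $D\circ\gamma^*=\sum_i\zeta_i\,D_i\circ\gamma^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a resolution of $Y$ which is an isomorphism over the smooth locus. For a prime $\mathfrak p$ of height one, $\Spec R_{\mathfrak p}\to Y$ lifts to the resolution by the valuative criterion. In \'etale coordinates $z$ near the image of the closed point, $\Omega=a\,(dz_1\wedge\dots\wedge dz_n)^{\otimes r}$ with $a$ regular. Hence
\begin{equation*}
\Omega(D_1,\dots,D_n)=a\det(D_iz_j)^r\in R_{\mathfrak p}.
\end{equation*}
Since $R=\bigcap R_{\mathfrak p}$, this proves (i).

In (ii) the vectors $D_i\circ\gamma^*$ form a basis of the tangent space, so the $\zeta_i$ exist in the fraction field. By Cramer's rule and (i),
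\begin{equation*}
\zeta_i^r=\frac{\Omega(D_1,\dots,D_{i-1},D,D_{i+1},\dots,D_n)}{\Omega(D_1,\dots,D_n)}\in R.
\end{equation*}
By normality, $\zeta_i\in R$.
\end{proof}

We will work with equations for $Y$ that vary in a family. A \emph{chart} is a morphism $Y\to S$ of affine schemes of finite type over $\C$, together with functions $y=(y_1,\dots,y_n)$, $w$ and $h$ on $Y$, a polynomial $P(y,w)$ with coefficients in $\cO(S)$, and positive integers $r$ and $l$. We put $J=\partial P/\partial w$, and we require the following for every $k$ and every $s\in S(k)$:
\begin{enumerate}[label=(\alph*)]
\item $Y_s$ is an $n$-dimensional variety with canonical singularities;
\item the map $(y,w)$ identifies $Y_s$ with the normalization of the hypersurface $\{P_s=0\}$, and $J$ is not identically zero on $Y_s$;
\item $h$ divides $J^r$, and $\Omega=h^{-1}(dy_1\wedge\dots\wedge dy_n)^{\otimes r}$ generates $\cO(rK_{Y_s})$;
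\item on some resolution of $Y_s$, the divisor of $J$ has simple normal crossing support and multiplicities at most $l$.
\end{enumerate}

If $S$ is a complex variety, to \emph{shrink} $S$ will mean to replace it by a smooth affine variety with a dominant map to $S$, and to pull back all families. The image of such a map contains a nonempty open set, so shrinking is harmless in a Noetherian induction on $S$.

\begin{lemma}\label{charts}
Let $S$ be a complex variety and $\cY\to S$ a separated morphism of finite type whose closed fibers are normal $n$-dimensional varieties with $\mathbb{Q}$-Cartier canonical divisor. After shrinking $S$, either no closed fiber has canonical singularities, or $\cY$ has a finite open cover by charts over $S$.
\end{lemma}

\begin{proof}
The family is defined over a countable field. So the geometric generic fiber is identified with a very general closed fiber by an isomorphism of fields $\ov{\C(S)}\cong\C$, and it is therefore a normal variety with $\mathbb{Q}$-Cartier canonical divisor. If it is not canonical, we spread out a resolution with a negative discrepancy and obtain the first alternative.

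Otherwise cover it by finitely many affine open sets on which $\cO(rK)$ has a generator $\Omega$. On each of them take a Noether normalization $y$ and a regular function $w$ which is a primitive element, with minimal polynomial $P$. The function $h=(dy_1\wedge\dots\wedge dy_n)^{\otimes r}/\Omega$ is regular. In codimension one it generates the $r$-th power of the different of $y$. By Dedekind's theorem $J$ lies in the different, so $h$ divides $J^r$. Finally choose a log resolution of $J$. These data and the properties (a)--(d) spread out after shrinking $S$ \cite[\S\S8--9]{EGA}.
\end{proof}

Fix a chart, and let $R$ be a normal domain containing $k$. By (b), a solution $(y,w)\in R^{n+1}$ of $P_s=0$ with $J(y,w)\neq0$ comes from a unique morphism $\Spec R\to Y_s$, and this morphism sends the generic point into the smooth locus. In particular we identify a germ $g$ having $J(g)\neq0$ with its components $(y,w)\in A^{n+1}$. Let $Dy=(\partial y_i/\partial x_j)$. By (c) and Lemma \ref{cramer} (i), such a germ is crepant if and only if
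\begin{equation}\label{criterion}
r\ord\det Dy=\ord h(g).
\end{equation}

\section{Estimates}

In this section we fix a chart $Y\to S$ and put $b=nl$. We begin with an a priori bound for the orders of vanishing along a crepant germ.

\begin{lemma}\label{orders}
Let $s\in S(k)$ and let $g$ be a crepant germ into $Y_s$. Then
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\ord J(g)\leq b$ and $\ord h(g)\leq rb$;
\item $\det Dy$ divides $J(g)$;
\item every germ that agrees with $g$ modulo $\m^{rb+2}$ is crepant.
\end{enumerate}
\end{lemma}

\begin{proof}
The valuation $\ord$ has a center on the resolution in (d). Near that center choose \'etale coordinates $z$ in which $J$ is a unit times a monomial. Each $\partial/\partial x_j$ lowers orders by at most one, and $\Omega$ is a regular multiple of $(dz_1\wedge\dots\wedge dz_n)^{\otimes r}$. Since $g$ is crepant,
\begin{equation*}
0\geq\ord\det\left(\frac{\partial z_i}{\partial x_j}\right)\geq\sum_i\ord z_i-n.
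\end{equation*}
All $\ord z_i$ are nonnegative, so $\ord J(g)\leq nl$. As $h$ divides $J^r$, we get (i). Next, $(\det Dy)^r$ is a unit times $h(g)$ and so divides $J(g)^r$. This gives (ii), because $A$ is factorial. Part (iii) follows from (i), (ii) and \eqref{criterion}.
\end{proof}

These bounds allow us to pass to limits, in the manner of de Fernex--Musta\c{t}\u{a} \cite{dFM}. Let $g_i$ be crepant germs over $\C$ into fibers $Y_{s_i}$. Choose an ultrafilter on the index set, and let $k$ be the corresponding ultrapower of $\C$. Taking the class of each Taylor coefficient defines a germ $g$ over $k$ into $Y_s$, where $s=(s_i)\in S(k)$. We call $g$ the \emph{limit} of the $g_i$. The orders of $J$, $h$ and $\det Dy$ are bounded, so $g$ is crepant by \eqref{criterion}.

We next set up a version of Drinfeld's model \cite{Dr}. Write $x=(t,u)$ with $u=(x_2,\dots,x_n)$, and let $B=k[[u]]$. For $e\geq1$, consider the affine space of triples
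\begin{equation*}
z=(q,\ov y,\ov w),
\end{equation*}
where $q$ is a monic polynomial in $t$ of degree $e$, $\ov y$ is an $n$-tuple of polynomials of degree less than $3e$, and $\ov w$ is a polynomial of degree less than $2e$. Let $\cD_s$ be the closed subscheme defined by
\begin{equation}\label{model}
P_s(\ov y,\ov w)\equiv0\mod q^3,\qquad J(\ov y,\ov w)\equiv0\mod q.
\end{equation}

Call a crepant germ $g$ \emph{prepared} if $e=\ord J(g)\geq1$ and $t^e$ occurs in $J(g)$. By Weierstrass preparation and division,
\begin{equation}\label{division}
J(g)=(\text{unit})\cdot q,\qquad y=\ov y+q^3a,\qquad w=\ov w+q^2\beta_0,
\end{equation}
where $q$, $\ov y$ and $\ov w$ have coefficients in $B$ and the degrees above. Taylor expansion at $(y,w)$ gives \eqref{model}, so we obtain a point $z(g)\in\cD_s(B)$. By Lemma \ref{orders} (ii), the matrix
\begin{equation*}
H=q\,(Dy)^{-1}
\end{equation*}
has entries in $A$. For a vector $\xi=(\xi_q,\xi_y,\xi_w)$ tangent to our affine space, define
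\begin{equation*}
\ell_g(\xi)=\text{the remainder of }H\xi_y\text{ on division by }q.
\end{equation*}
This is a linear map whose matrix has entries in $B$. It measures the failure of $\xi_y$ to come from a vector field on the source. The next lemma says that it vanishes on all limits of secants of $\cD_s$ at $z(g)$.

\begin{lemma}\label{secant}
Let $g$ be a prepared crepant germ and let $\K$ be an algebraic closure of the fraction field of $B$. Let $z(\sigma),z'(\sigma)\in\cD_s(\K[[\sigma]])$ satisfy $z(0)=z'(0)=z(g)$ and
\begin{equation*}
z'(\sigma)-z(\sigma)=\sigma^j\xi+O(\sigma^{j+1})
\end{equation*}
for some $j\geq1$. Then $\ell_g(\xi)=0$.
\end{lemma}

\begin{proof}
Fix a root $t_0\in\K$ of $q$ and let $R=\K[[t-t_0]]$. The isomorphisms $A/(q^i)\cong B[t]/(q^i)$ give a homomorphism $A\to R$. The derivations $\partial/\partial x_2,\dots,\partial/\partial x_n$ of $B$ extend uniquely to $\K$. Together with $\partial/\partial t$ they extend to $\K[t]$, by continuity to $R$, and coefficientwise to $R[[\sigma]]$. By continuity, $A\to R$ commutes with these derivations. The image of $q$ in $R$ is nonzero, and hence so are those of $J(g)$, $h(g)$ and $\det Dy$.

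We first turn $z(\sigma)$ into a deformation of $g$. With $a$ as in \eqref{division}, put
\begin{equation*}
y(\sigma)=\ov y(\sigma)+q(\sigma)^3a.
\end{equation*}
By \eqref{model}, for an unknown $\beta$,
\begin{equation*}
P_s\big(y(\sigma),\ov w(\sigma)+q(\sigma)^2\beta\big)=q(\sigma)^3\big(p_0+p_1\beta+q(\sigma)\beta^2p_2(\beta)\big),
\end{equation*}
where $p_0,p_1\in R[[\sigma]]$ and $p_2$ is a polynomial over $R[[\sigma]]$. At $\sigma=0$ we have $p_1\equiv J(g)/q$ modulo $q$, so $p_1$ is a unit. Also $q(\sigma)$ lies in the maximal ideal. By Hensel's lemma the last factor has a unique root $\beta\in R[[\sigma]]$, and by uniqueness over $R$ it reduces to $\beta_0$. At the resulting solution of $P_s=0$, $J$ is a unit times $q(\sigma)$. We thus obtain a morphism
\begin{equation*}
\gamma:\Spec R[[\sigma]]\to Y_s
\end{equation*}
which is induced by $g$ at $\sigma=0$.

By Lemma \ref{cramer} (i), $(\det Dy(\sigma))^r/h(\gamma)$ lies in $R[[\sigma]]$. It is a unit, because $g$ is crepant. Applying Lemma \ref{cramer} (ii) to $\partial/\partial\sigma$, and repeating the construction for $z'(\sigma)$ with the same $a$, we find
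\begin{equation}\label{transport}
\frac{\partial y(\sigma)}{\partial\sigma}=Dy(\sigma)\,\zeta,\qquad
\frac{\partial y'(\sigma)}{\partial\sigma}=Dy'(\sigma)\,\zeta',\qquad\zeta,\zeta'\in R[[\sigma]]^n.
\end{equation}
Now $y'(\sigma)-y(\sigma)=\sigma^j\eta+O(\sigma^{j+1})$, where $\eta=\xi_y+3q^2\xi_qa$. Subtracting the equations in \eqref{transport},
\begin{equation*}
j\sigma^{j-1}\eta=Dy(\sigma)(\zeta'-\zeta)+O(\sigma^j).
\end{equation*}
Since $\det Dy\neq0$ in the domain $R$, the vector $\zeta'-\zeta$ is divisible by $\sigma^{j-1}$, and $\eta\in Dy\cdot R^n$. Therefore $H\eta\in qR^n$, and so $H\xi_y\in qR^n$. This holds at every root $t_0$ of $q$, which proves the lemma.
\end{proof}

For crepant germs $g,g'$ into the same fiber, let
\begin{equation*}
d(g,g')=\ord(y'-y,\,w'-w).
\end{equation*}
Our main estimate says that when $d(g,g')$ is large, the difference of the germs comes from a vector field, up to an error of much higher order.

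\begin{lemma}\label{estimate}
For every $L\geq 0$ there is an $N_0$ with the following property. Let $s\in S(\C)$ and let $g,g'$ be crepant germs into $Y_s$ with $N_0\leq N=d(g,g')<\infty$. Then there is a $\zeta\in\C[[x]]^n$ such that
\begin{equation}\label{eqestimate}
\ord\zeta\geq N-b,\qquad\ord(y'-y-Dy\,\zeta)\geq N+L.
\end{equation}
\end{lemma}

\begin{proof}
If $J(g)$ is a unit then $Dy$ is invertible, and we take $\zeta=(Dy)^{-1}(y'-y)$. So if the lemma fails, there are counterexamples $g_i,g_i'$ with $N_i\to\infty$ and $1\leq\ord J(g_i)\leq b$. After passing to a subsequence and making linear changes of $x$, all these germs are prepared with the same $e$. For the moment we drop the index $i$.

The initial form of $q$ is monic of degree $e$ in $t$. Comparing initial forms shows that division of an element of $\m^N$ by $q^j$ has remainder in $\m^N$ and quotient in $\m^{N-je}$. The same holds for $q'$. Since $J(g)\equiv J(g')$ modulo $\m^N$, dividing $q$ by $q'$ gives $q'-q\in\m^N$. Next, $\ov y'-\ov y$ is the remainder of $y'-y+(q^3-q'^3)a$ on division by $q'^3$, so it lies in $\m^N$. Similarly $\ov w'-\ov w\in\m^N$. Hence
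\begin{equation}\label{zclose}
\ord\big(z(g')-z(g)\big)\geq N-3e.
\end{equation}

Divide $H(y'-y)=q\zeta+\rho$. Then $\ord\zeta\geq N-e$, and multiplying by $Dy$ gives
\begin{equation*}
q\,(y'-y-Dy\,\zeta)=Dy\,\rho.
\end{equation*}
By \eqref{division}, $y'-y\equiv\ov y'-\ov y+(q'-q)^3a'$ modulo $q$, and so
\begin{equation*}
\rho\equiv\ell_g\big(z(g')-z(g)\big)\mod\m^{3N}.
\end{equation*}
Thus \eqref{eqestimate} will hold for some large $i$, giving a contradiction, once we show that
\begin{equation}\label{goal}
\ord\ell_{g_i}\big(z(g_i')-z(g_i)\big)\geq N_i+L+e\quad\text{for infinitely many }i.
\end{equation}
In proving \eqref{goal} we may assume that $z(g_i')\neq z(g_i)$ for all $i$.

Choose a nonprincipal ultrafilter. Let $g$ now denote the limit of the $g_i$. It is a prepared crepant germ into a fiber $Y_s$ over the ultrapower $k$ of $\C$. Let $B^*$ and $F$ be the ultrapowers of $\C[[u]]$ and of its fraction field. Define
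\begin{align*}
V&=\{f\in F:\ord f\geq-c\text{ for some }c\in\mathbb{N}\},\\
\mathfrak p&=\{f\in F:\ord f\geq c\text{ for all }c\in\mathbb{N}\}.
\end{align*}
Then $V$ is a valuation ring of $F$ containing $B^*$, with maximal ideal $\mathfrak p$. Taking classes of coefficients gives a surjection $B^*\to B=k[[u]]$ with kernel $B^*\cap\mathfrak p$. So $B$ is a subring of the field $\kappa=V/\mathfrak p$.

The identities \eqref{division} and $Dy\,H=qI$ pass to the limit, and Weierstrass division is unique. Therefore the points
\begin{equation*}
z=(z(g_i)),\qquad z'=(z(g_i'))
\end{equation*}
of $\cD_s(V)$ both reduce to $z(g)$ modulo $\mathfrak p$; for $z'$ we also use \eqref{zclose}. For the same reason $(\ell_{g_i})$ reduces to $\ell_g$. Let $\lambda=(\lambda_i)$ be a coordinate of $z'-z$ of least order. Then $\xi=(z'-z)/\lambda$ has entries in $V$ and a nonzero reduction $\ov\xi$.

Let $\mathcal C$ be the closure of
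\begin{equation*}
\big\{(z_1,z_2,[z_2-z_1]):z_1\neq z_2\big\}\subset\cD_s\times\cD_s\times\mathbb{P},
\end{equation*}
where $\mathbb{P}$ is the projective space of directions. The $V$-point $(z,z',[\xi])$ lies generically in $\mathcal C$. So $[\ov\xi]$ is a $\kappa$-point of the fiber $\mathcal C_0$ of $\mathcal C$ over $(z(g),z(g))$. This fiber is a projective scheme over the fraction field of $B$. Each $\K$-point of $\mathcal C_0$ lies on an irreducible curve in $\mathcal C_{\K}$ along which $z_1\neq z_2$ generically. Parametrizing a branch of that curve and applying Lemma \ref{secant}, we see that $\ell_g$ vanishes on $\mathcal C_0(\K)$. By the Nullstellensatz it vanishes at all field-valued points of $\mathcal C_0$. Hence $\ell_g(\ov\xi)=0$.

This says that the entries of $(\ell_{g_i})(\xi)$ lie in $\mathfrak p$. So for each $c\in\mathbb{N}$, and all $i$ in a set belonging to the ultrafilter,
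\begin{equation*}
\ord\ell_{g_i}\big(z(g_i')-z(g_i)\big)\geq\ord\lambda_i+c\geq N_i-3e+c.
\end{equation*}
Taking $c=L+4e$ gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{determinacy}]
By Lemma \ref{charts} and Noetherian induction on $S$, it is enough to treat a chart. Apply Lemma \ref{estimate} with $L=b+1$, and let
\begin{equation*}
m=\max(N_0,\ 3b+1,\ rb+2).
\end{equation*}
Then $g'$ is crepant by Lemma \ref{orders} (iii). Suppose that $g'\neq g$, put $N=d(g,g')\geq m$, and take $\zeta$ as in \eqref{eqestimate}. Since $\ord\zeta\geq2$, the map $x\mapsto x+\zeta$ is a change of coordinates. Let $\tilde g=(\tilde y,\tilde w)$ be the crepant germ $g(x+\zeta)$. By Taylor's formula,
\begin{equation*}
\ord(y'-\tilde y)\geq\min\big(N+b+1,\ 2(N-b)\big)=N+b+1,
\end{equation*}
and $\ord(w'-\tilde w)\geq N-b>b$. Both germs satisfy $P_s=0$, so
\begin{equation*}
(w'-\tilde w)\big(J(\tilde g)+O(w'-\tilde w)\big)\in\m^{N+b+1}.
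\end{equation*}
The second factor has order at most $b$. Hence $d(\tilde g,g')\geq N+1$.

We now repeat this step with $\tilde g$ in place of $g$. The orders of the successive vector fields $\zeta$ tend to infinity, so the changes of coordinates compose to a formal automorphism $\phi$ with $g\circ\phi=g'$.
\end{proof}

\section{Boundedness and finiteness}

We first collect all crepant germs into one space of finite type. By an \emph{atlas} of a complex variety $Y$ we mean a crepant morphism $G:W\to Y$, with $W$ a smooth affine scheme of finite type, such that every crepant germ into $Y$ is equivalent to the germ of $G$ at some point.

\begin{lemma}\label{atlas}
Let $S$ be a complex variety and let $\cY\to S$ have a finite open cover by charts. After shrinking $S$, there are a smooth affine morphism $W\to S$ of finite type and an $S$-morphism $G:W\to\cY$ such that $W_s\to Y_s$ is an atlas for every $s\in S(\C)$.
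\end{lemma}

\begin{proof}
Taking disjoint unions, we reduce to one chart $Y\to S$. Let $m\geq rb+2$ be as in Theorem \ref{determinacy}. By the \emph{jet} of a germ we mean its reduction modulo $\m^m$. The maps from $\Spec\C[x]/\m^m$ to the fibers of $Y$ form an affine scheme $\mathcal J$ of finite type over $S$. Let $\mathcal G\subset\mathcal J(\C)$ be the set of jets of crepant germs.

A \emph{patch} will be a quasi-finite morphism $T\to S$, a smooth affine morphism $W\to T$ of finite type, and an $S$-morphism $W\to Y$ which is crepant on each fiber $W_\tau$. It \emph{realizes} the jets of the maps $W_\tau\to Y_s$ at all points and in all systems of formal coordinates. These jets form a constructible subset of $\mathcal J$, by Chevalley's theorem.

Let $\Sigma\subset\mathcal J$ be a closed subvariety in which $\mathcal G\cap\Sigma$ is dense. We claim that some patch realizes a nonempty open subset of $\Sigma$.

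Choose a crepant germ for each jet in $\mathcal G\cap\Sigma$, and an ultrafilter on this set containing all its nonempty Zariski open subsets. The limit is a crepant germ over a field $k$ whose jet lies over the generic point of $\Sigma$. By Artin approximation \cite{A1}, this is also the jet of a morphism defined on a connected affine \'etale neighborhood of $0\in\mathbb{A}^n_k$. That morphism is crepant near the base point by Lemma \ref{orders} (iii), and we make the neighborhood smaller so that it is crepant everywhere.

Spread this out over a finitely generated $\C$-subalgebra of $k$ containing $\cO(\Sigma)$. We obtain a smooth affine variety $T_1$ dominating $\Sigma$, an affine \'etale morphism $W\to T_1\times\mathbb{A}^n$ with a section $p$ over $T_1\times\{0\}$, and a fiberwise crepant $S$-morphism $G:W\to Y$. The jet of $G|_{W_\tau}$ at $p(\tau)$ is the image of $\tau$ in $\Sigma$. By generic smoothness, after replacing $T_1$ by an open subset, $T_1\to S$ factors through an \'etale map
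\begin{equation*}
T_1\to S_1\times\mathbb{A}^d,
\end{equation*}
where $S_1\subset S$ is a smooth locally closed subvariety. Let $\theta_1,\dots,\theta_d$ be the coordinates on $\mathbb{A}^d$, and let $T\subset T_1$ be a nonempty level set of $\theta$. Then $W|_T$ is a patch.

Fix $\tau_0\in T$, lying over $s\in S_1$. The part of $W$ over $s$ is smooth, with \'etale coordinates $(x,\theta)$, and it maps to the fixed variety $Y_s$. Lemma \ref{cramer} (ii) gives regular vector fields
\begin{equation*}
\frac{\partial}{\partial\theta_j}-\sum_i\zeta_{ij}\frac{\partial}{\partial x_i},\qquad j=1,\dots,d,
\end{equation*}
along which $G$ is constant. Let $\tau\in T_1$ lie over $s$ and be close to $\tau_0$ in the Euclidean topology. Composing the flows of these fields identifies a neighborhood of $p(\tau)$ in $W_\tau$ with an open subset of $W_{\tau_0}$, compatibly with $G$. So our patch realizes the jet at $p(\tau)$.

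The set of $\tau\in T_1$ whose jet is realized is constructible. We have shown that its fibers have dimension $d$ over the image of $T$, which is dense and open in $S_1$. It therefore contains a nonempty Zariski open subset of $T_1$. Since $T_1$ dominates $\Sigma$, the claim follows.

By Noetherian induction on closed subsets of $\mathcal J$, finitely many patches realize all of $\mathcal G$. By Theorem \ref{determinacy}, every crepant germ is equivalent to a germ of one of them. After shrinking $S$, the base of each patch is a finite, possibly empty, disjoint union of copies of $S$. We let $W$ be the disjoint union of the patches.
\end{proof}

Next we recover the crepant resolutions of $Y$ from an atlas $G:W\to Y$. Let $W^\circ$ be the preimage of the smooth locus of $Y$. It is dense in $W$ and \'etale over $Y$. Define
\begin{equation*}
\cR=\ov{W^\circ\times_YW^\circ}\subset W\times W,
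\end{equation*}
with its reduced structure, and let $Z\subset\cR$ be the closed set where $\pr_1:\cR\to W$ is not \'etale. Write $Z=Z_1\cup\dots\cup Z_c$ with each $Z_\alpha$ closed and irreducible. For $\varepsilon\in\{1,2\}^c$, put
\begin{equation*}
U_\varepsilon=W\setminus\bigcup_{\alpha=1}^c\ov{\pr_{\varepsilon_\alpha}(Z_\alpha)}.
\end{equation*}
The idea of counting open sets by the components of a bad locus in the product goes back to Bia{\l}ynicki-Birula \cite{BB}.

\begin{lemma}\label{gluing}
Every crepant resolution $f:M\to Y$ is isomorphic over $Y$ to the quotient of some $U_\varepsilon$ by $\cR\cap(U_\varepsilon\times U_\varepsilon)$, and for this $\varepsilon$ the relation is an \'etale equivalence relation. In particular, $Y$ has at most $2^c$ crepant resolutions.
\end{lemma}

\begin{proof}
Over the smooth locus of $Y$ the map $f$ is \'etale, proper and birational, hence an isomorphism. So $\psi=f^{-1}\circ G$ is defined on $W^\circ$. Let $\Lambda\subset W\times_YM$ be the closure of its graph. The map $\Lambda\to W$ is proper and birational. Let $W_M$ be the largest open set over which it is an isomorphism. This is the domain of definition of $\psi$. Closure commutes with flat base change, so $p\in W_M$ as soon as $\psi$ extends to $\Spec\widehat\cO_{W,p}$.

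The morphism $\psi:W_M\to M$ is \'etale, since $f$ and $G$ are both crepant. It is surjective, since the germ of $f$ at any point is equivalent to a germ of $G$. As $M$ is separated, $W_M\times_MW_M$ is closed in $W_M\times W_M$. It is also \'etale over $W_M$, so it is reduced and its part over $W^\circ$ is dense. Therefore
\begin{equation*}
W_M\times_MW_M=\cR\cap(W_M\times W_M),
\end{equation*}
and $M$ is the quotient of $W_M$ by this relation. It remains to show that $W_M$ is one of the $U_\varepsilon$.

The set $Z$ does not meet $W_M\times W_M$. Two nonempty open subsets of $Z_\alpha$ must intersect, so $W_M$ misses either $\pr_1(Z_\alpha)$ or $\pr_2(Z_\alpha)$. Being open, it also misses the closure. Thus $W_M\subset U_\varepsilon$ for some $\varepsilon$.

Conversely, let $p\in U_\varepsilon$. Since $\Lambda\to W$ and $\psi$ are surjective, there is a $p'\in W_M$ with $(p,\psi(p'))\in\Lambda$. The map $\mathrm{id}\times\psi$ is open, so $(p,p')\in\cR$. This point lies in $U_\varepsilon\times U_\varepsilon$, which misses $Z$ by construction. Hence $\pr_1$ is \'etale at $(p,p')$, and $\psi\circ\pr_2\circ\pr_1^{-1}$ extends $\psi$ to $\Spec\widehat\cO_{W,p}$. So $p\in W_M$.
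\end{proof}

We can now bound the crepant resolutions of all members of a family at once.

\begin{theorem}\label{families}
Let $\cY\to S$ be a separated morphism of schemes of finite type over $\C$ whose closed fibers are normal $n$-dimensional varieties with $\mathbb{Q}$-Cartier canonical divisor. There are a smooth scheme $T$ of finite type over $\C$, a morphism $T\to S$, an algebraic space $\cM$ smooth over $T$, and a proper $T$-morphism
\begin{equation*}
\cM\to\cY\times_ST
\end{equation*}
whose fibers over $T(\C)$ are, up to isomorphism, exactly the crepant resolutions of the varieties $Y_s$. The number of crepant resolutions of $Y_s$ is bounded independently of $s$.
\end{theorem}

\begin{proof}
By Noetherian induction we may assume that $S$ is a variety, and we may shrink it. A fiber that is not canonical has no crepant resolution. So by Lemmas \ref{charts} and \ref{atlas} we may assume that there is a family of atlases $W\to\cY$.

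Form $\cR$, the $Z_\alpha$ and the $U_\varepsilon$ on the geometric generic fiber, and spread them out. After shrinking $S$, their fibers over each $s\in S(\C)$ are the corresponding objects for $W_s\to Y_s$ \cite[\S9]{EGA}. Lemma \ref{gluing} now gives the uniform bound $2^c$.

For each $\varepsilon$, let $S_\varepsilon$ be the set of $s\in S(\C)$ for which $(U_\varepsilon)_s$ presents a crepant resolution as in Lemma \ref{gluing}. If $S_\varepsilon$ is not dense, we remove its closure from $S$ and discard $\varepsilon$. Suppose that it is dense. Being an \'etale equivalence relation is a constructible condition on fibers. So after passing to an open subset of $S$, the restriction of $\cR$ to $U_\varepsilon$ is a closed \'etale equivalence relation. Its quotient $\cM_\varepsilon$ is an algebraic space, separated, smooth and of finite type over $S$. It has a fiberwise crepant morphism to $\cY$, which is an open immersion over the smooth locus of each fiber.

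By Nagata's theorem for algebraic spaces \cite{CLO}, $\cM_\varepsilon$ is a dense open subspace of a space $\ov{\cM}_\varepsilon$ proper over $\cY$. After passing to an open subset of $S$, it is nonempty and dense in every fiber. For $s\in S_\varepsilon$ the fiber of $\cM_\varepsilon$ is already proper over $Y_s$, so the boundary has empty fiber there. The image of the boundary in $S$ is constructible and misses a dense set, so we can remove its closure. Then $\cM_\varepsilon\to\cY$ is proper, and all of its fibers over $S(\C)$ are crepant resolutions.

We take $\cM$ to be the disjoint union of the remaining $\cM_\varepsilon$, and $T$ the corresponding union of copies of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be a smooth Hermitian minimal model of general type. Since $K_M$ is big, $M$ is Moishezon, and hence it is the analytic space of a smooth proper algebraic space \cite{A2}. Its canonical ring is that of a projective modification, so it is finitely generated \cite{BCHM}. The canonical model $Y$ has canonical singularities and ample canonical divisor.

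Choose a smooth projective $X$ with birational morphisms $\mu:X\to M$ and $\pi:X\to Y$, and write
\begin{equation*}
K_X=\mu^*K_M+F_M=\pi^*K_Y+F_Y.
\end{equation*}
For sufficiently divisible $j$, the fixed part of $|jK_X|$ is $jF_Y$, and it contains $jF_M$. So $F=F_Y-F_M$ is effective and $\pi$-exceptional. It is also $\pi$-nef, because $K_M$ has nonnegative degree on every curve. The negativity lemma \cite[Lemma 3.39]{KM} gives $F=0$. Hence $|jK_M|$ is free and defines a crepant resolution $M\to Y$. In particular $K_Y^n=K_M^n$ is a positive integer.

By Hacon--McKernan--Xu \cite[Theorem 1.1]{HMX}, in the form stated in \cite[\S2.4]{MST}, the $n$-dimensional projective log terminal varieties with ample canonical divisor of a given volume are exactly the closed fibers of a projective family of finite type. Let $\cY\to S$ be the union of these families over the integer volumes up to $v$, and apply Theorem \ref{families}. The resulting morphism $\cM\to T$ is smooth and proper, and every $M$ with $K_M^n\leq v$ is one of its fibers. Conversely, a multiple of the canonical bundle of each fiber is the birational pullback of an ample line bundle, so the canonical bundle is nef and big, with volume at most $v$.

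The scheme $T$ has finitely many connected components. This gives finitely many deformation types, and by Ehresmann's theorem finitely many diffeomorphism types. The last assertion is the uniform bound in Theorem \ref{families}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The form $-\Ric(\omega)$ is the curvature of a metric on $K_M$. It is semipositive, so $K_M$ is nef. It is positive at a point, so $K_M$ is big by the solution of the Grauert--Riemenschneider conjecture \cite{Si, De}. Finally,
\begin{equation*}
(2\pi)^nK_M^n=\int_M(-\Ric(\omega))^n\leq\int_M\omega^n\leq v,
\end{equation*}
and Theorem \ref{main} applies.
\end{proof}

\end{document}
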